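# Disjoint-Paths Logic, Local Certificates, and Network Flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let φ be a sentence of first-order logic with disjoint-paths predicates. We show that the graphs that satisfy φ and exclude a fixed topological minor have a proof labelling scheme with certificates of O(log n) bits. In particular, such a scheme exists for every class defined by finitely many excluded topological minors and for every class closed under immersions. In the first part we use flows to reduce the certification of any monadic second-order property to unbreakable graphs. In the second part we treat disjoint-paths logic on these graphs.

## Introduction

A proof labelling scheme lets the vertices of a connected graph verify a global property [17]. Every vertex receives a certificate and compares it with those of its neighbours. The graph has the property if and only if some choice of certificates satisfies all vertices. A scheme is *compact* if O(log n) bits suffice on graphs with n vertices. Already acyclicity needs that many [14].

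Two general theorems provide compact schemes for sparse graphs. Cook, Kim, and Masařík [6] certify guarded second-order properties of graphs of bounded tree width. Blin et al. [1] certify first-order properties on classes of bounded expansion. Outside these two settings there are schemes for individual properties, such as planarity [10], bounded genus [9, 11], and edge connectivity [5]. Feuilloley et al. [10] asked about classes defined by excluded minors, and the question is taken up in [4, 6]. These papers settle the case of a planar excluded minor, but not that of K₅. The corresponding problem for excluded *topological* minors is more general. Such a class may contain all cubic graphs, so its members need have neither small separators nor a description in terms of surfaces.

In this article we solve the problem for topological minors, and we do so for a whole logic. Disjoint-paths logic FO+DP, introduced in [27], extends first-order logic by predicates stating that given pairs of vertices are joined by disjoint paths. We prove that, for every FO+DP-sentence φ and every h, *the models of φ without a subdivision of K_h have a compact scheme*. No promise about the input graph is needed. This covers all classes defined by finitely many excluded topological minors, and thereby the minor-closed ones, as well as all immersion-closed classes. We also show that the theorem does not extend to classes of bounded expansion.

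Our starting point is the method by which Blumensath [2] encodes finite sets of vertices by single vertices. An edge is stored at one of its ends, using a bounded orientation. For more general sets he obtains a bounded flow from the Max-Flow Min-Cut Theorem, decomposes it into paths of bounded overlap, and writes these paths onto the edges. We apply this idea to the separators of a recursive decomposition. Each separator is represented by one vertex, which reaches the others along such paths. The result is a reduction to unbreakable graphs, analogous to that of Lokshtanov et al. [19] for algorithms.

Several other ideas are borrowed. The device of halving the flow is due to Bojańczyk and Pilipczuk [3] and is also used in [6]. Our tiles are a variant of the well-linked sets of Korhonen [16]. The case distinction for unbreakable graphs, and the first-order definition of disjoint paths in the presence of a clique minor, follow the model-checking algorithm of Schirrmacher et al. [26], which builds on [13]. Comparing paths in a graph with curves on a surface goes back to Robertson and Seymour [20], and confining them to a few rails in an annulus is the subject of [12].

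Section 1 contains the basic tools, and Section 2 the reduction to unbreakable graphs. In Section 3 we certify local properties. Sections 4 and 5 deal with the two kinds of unbreakable graphs. The main theorem and its consequences follow in Section 6.

## 1. Certificates and overlays

Graphs are finite and simple. Their vertices, and in auxiliary graphs also their edges, may carry any number of colours from a fixed finite set. A *separation* is a pair (A,B) of vertex sets that cover the graph, with no edge between A∖B and B∖A. Its *order* is |A∩B|. We write MSO for monadic second-order logic and GSO for its extension by quantifiers over edge sets. 'Bounded' always means bounded independently of the graph.

**Definition 1.1.** FO+DP is first-order logic with additional atoms dp(x₁,y₁,…,x_r,y_r). Such an atom states that there are pairwise vertex-disjoint paths from x_i to y_i, where paths of length 0 are allowed. We call these paths a *linkage* and their ends *terminals*. A sentence has *width* r if its atoms involve at most r pairs.

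Every FO+DP-sentence is equivalent to an MSO-sentence. The logic can state that a fixed graph is a minor or a topological minor.

**Definition 1.2.** A *network* is a connected graph whose vertices have distinct identifiers of b bits.

(a) A *proof labelling scheme* for a class 𝒞 is a rule by which each vertex accepts or rejects, given its identifier, its colours, and the certificates of itself and its neighbours. A network must belong to 𝒞 if and only if some certificates make all vertices accept. The scheme is *compact* if certificates of O(b) bits suffice. As usual, one takes b = O(log n).

(b) Let f map connected graphs to a finite set. Consider rules by which each vertex either rejects or outputs a value, given its identifier, its colours, and the colours and certificates of its incident *edges*. We call f *certifiable on* a class 𝒦 if some such rule has the following properties.

- On every network G, whether in 𝒦 or not, if no vertex rejects then all output f(G).
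- Every network in 𝒦 has certificates of O(b) bits for which no vertex rejects.

A sentence is certifiable if its truth value is.

A rooted spanning tree is certified by parent pointers, depths, and the identifier of the root [17]. With such a tree in each component of a marked subgraph we can name the components, broadcast O(b) bits in each of them, and count marked vertices. Subtree sizes also certify a depth-first numbering of the vertices. We use these facts freely. By broadcasting which rule is in force, we see that a function certifiable on two classes is certifiable on their union.

**Definition 1.3.** An *overlay* of G is a graph U in which every vertex has a *host* in G and every edge has a *route*, that is, a walk in G between the hosts of its ends. It has *load* c if the routes use each edge of G at most c times in total, and each vertex v hosts at most c·deg(v) vertices and ends of edges.

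**Lemma 1.4.** *An overlay of bounded load, with O(b) bits of data on each vertex and edge, can be written into certificates of O(b) bits on the edges of G. There is a local test which these certificates pass. Any certificates passing it describe a graph with data, in which every host knows its vertices and their incident edges.*

*Proof.* A vertex of U is named by its host and a serial number. Every host distributes the list of its vertices and edges over its own incident edges. An edge uu′ with distinct hosts is written, with its data and a direction, on every edge of its route.

For each such record, a vertex computes the number of outgoing copies minus the number of incoming ones. This must be 1 if it lists the record at u, −1 if it lists it at u′, and 0 otherwise. These numbers sum to 0. Hence an edge is listed at one end if and only if it is listed at the other. ∎

Thus we can run any rule on the components of an overlay. The hosts must check that U is the intended graph. We comment on this only where it is not immediate.

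**Theorem 1.5** (Cook, Kim, Masařík [6]). *For every GSO-sentence ψ and every w, the class of graphs of tree width at most w satisfying ψ has a compact scheme.*

In [6] graphs are uncoloured and the identifiers are 1,…,n. We reduce to this case by coding colours as pendant gadgets in an overlay and by certifying a depth-first numbering. Applying the theorem to ψ and ¬ψ, and copying certificates onto the edges, shows that ψ is certifiable on every class of bounded tree width.

**Lemma 1.6.** *Suppose that no graph in 𝒞 contains a subdivision of K_h and that membership in 𝒞 is certifiable on 𝒞. Then 𝒞 has a compact scheme.*

*Proof.* By a theorem of Mader (see [7]), all subgraphs of graphs in 𝒞 have bounded average degree. Hence the graphs in 𝒞 have orientations of bounded indegree [2, Section 1]. Each vertex stores its identifier and the certificates of its incoming edges, labelled by their tails. Both ends of an edge then read the same entry. ∎

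**Lemma 1.7.** *Suppose that every graph X in 𝒦 has a set A of at most a vertices such that some component X′ of X−A misses only boundedly many vertices of X. If all sentences of width r+a are certifiable on the graphs X′, arbitrarily coloured, then all sentences of width r are certifiable on 𝒦.*

*Proof.* Broadcast A and the graph X−V(X′), and colour X′ by the neighbourhoods of the vertices of A. Split each quantifier into one over X′ and finitely many explicit cases.

For an atom dp, take the disjunction over all ways in which a linkage can run outside X′. At most r+a segments remain in X′, since each starts at a terminal x_i or directly after a vertex of A. Their ends can be quantified with the help of the new colours. ∎

## 2. Flows and unbreakable graphs

**Definition 2.1.** A graph is *(q,k)-unbreakable* if every separation of order at most k has a side with at most q vertices.

Throughout this section we fix an MSO-sentence φ and a number k ≥ 1, and we set K := 2k.

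A *rooted graph* is a graph with a list of distinct vertices. The sum F⊕C identifies corresponding roots, uniting their colours and merging parallel edges. Two connected rooted graphs F and F′ with equally many roots have the same *type* if F⊕C and F′⊕C agree on φ whenever these sums are connected.

If a connected rooted graph is glued together from connected pieces along their roots, then replacing a piece by one of the same type preserves the type of the whole. By the composition theorem for MSO, the type is determined by the MSO-theory of the quantifier rank of φ. Hence, for each number of roots, there are finitely many types, and each is MSO-definable.

**Definition 2.2.** A *tile* is a connected rooted graph T with at most K roots such that:

- (T1) every component obtained by deleting the roots is adjacent to all roots;
- (T2) for every separation (A,B) of T, one of A∖B and B∖A contains at most as many roots as A∩B contains non-roots.

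For every type with at most 3K roots we fix a *representative*. We choose a tile whenever the type contains one.

Let G be a connected graph with at least one edge. A *part* Y of G is a nonempty set of edges together with their ends. Its *boundary* ∂Y consists of the vertices of Y incident with an edge outside Y. We regard Y as rooted at ∂Y. A partition of a part is a partition of its edges. Note that G and all single edges are tiles.

**Lemma 2.3.** *There is a number p, depending only on K, such that every part Y with |∂Y| ≤ K can be partitioned into at most p tiles.*

*Proof.* We use induction on |∂Y|. If ∂Y is empty then Y = G. Otherwise, for every proper subset N of ∂Y, split off the components of Y−∂Y with neighbourhood N, together with their incident edges. The induction hypothesis applies to these parts. It also applies to the remainder Y′ unless ∂Y′ = ∂Y. In that case Y′ satisfies (T1).

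If a separation violates (T2), it splits Y′ into two parts with smaller boundaries. If none does, then Y′ is connected, since each of its components contains a root. Hence it is a tile. ∎

Starting with G, we partition every tile that has more than one edge into as few tiles as possible, but at least two. We call these its *subtiles*. A *family* is a nonempty set of subtiles of one tile, and we identify it with its union. Minimality and Lemma 2.3 give:

(S) *A family Y that omits some subtile and satisfies |∂Y| ≤ K has at most p members.*

A family is *solid* if it cannot be split into two families that have more than p members each and share at most k vertices.

**Lemma 2.4.**

(a) *Every family Y splits into at most 2^{|∂Y|} connected solid families, each with at most |∂Y| boundary vertices.*

(b) *There is a number q such that replacing all members of a solid family by their representatives yields a (q,k)-unbreakable graph.*

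*Proof.* (a) A disconnected family splits into two with smaller boundaries. Suppose that Y₁, Y₂ witness that Y is not solid. Then |∂Y₁|+|∂Y₂| ≤ |∂Y|+2k, while |∂Y_i| > 2k by (S). Again both boundaries are smaller than that of Y. The claim follows by induction.

(b) Let (A,B) be a separation of order at most k of the new graph. For a member T, let s_T be the number of non-roots of its representative in A∩B. By (T2) we can divide the members into Y_A and Y_B such that each T in Y_A has at most s_T roots in B∖A, and each T in Y_B has at most s_T roots in A∖B. A common vertex of Y_A and Y_B is one of these roots or a root in A∩B. So there are at most k common vertices. By solidity and symmetry we may assume that Y_B has at most p members.

Consider a member T of Y_A whose representative meets B∖A. There are at most k such members with s_T > 0. If s_T = 0, then B∖A contains no root of T but a whole component of non-roots. By (T1), all roots of T then lie in A∩B. By (S), at most p+1 members have this property. Hence B∖A meets at most 2p+k+1 representatives, and |B| is bounded. ∎

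The boundaries of the tiles cannot in general be connected by paths of bounded overlap. We therefore regroup the tiles.

**Definition 2.5.** A *decomposition* of G is a rooted tree of connected parts with at most 3K boundary vertices each. Its root is G, its leaves are single edges, and every other member is partitioned by its children, of which there are at least two. The *local graph* of a member is obtained by replacing its children by their representatives. The local graph of a leaf is the leaf itself.

**Proposition 2.6.** *Every connected graph G with an edge has a decomposition such that:*

(i) *every local graph has bounded tree width or is (q,k)-unbreakable;*

(ii) *there are paths joining the first boundary vertex of each member to its other boundary vertices, and every edge lies on boundedly many of these paths.*

*Proof.* A *request* is a pair of vertices to be joined. Each member issues at most 3K requests. We process certain tiles from the top down, starting with G. A tile T is processed with a list of m ≤ M := 12K³ requests between vertices of ∂T, its own included. If T is an edge, all of them are routed along it. Assume that it is not.

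*The children of T.* Let {u,v} be a most frequent request. Among T and its iterated subtiles, call those *essential* that contain an edge of every u–v path in T. If there are no requests, only T is essential. A tile with an essential subtile is essential. An inessential subtile of an essential tile is called *outer*.

Let T′ be essential, with essential subtiles T₁,…,T_l. Partition T into the subtiles of T′ and the single edges outside T′, and form the incidence graph between these parts and their vertices. There the T_i are cut vertices separating u from v. Number them in the order in which a u–v path meets them. Then every path between two of them passes through those in between.

Consequently, only consecutive T_i share vertices. Likewise, a component D of the union of the outer subtiles of T′ meets at most two of the T_i, and these are consecutive. Hence

∂D ⊆ ∂T′ ∪ ∂T_i ∪ ∂T_{i+1} for some 0 ≤ i ≤ l,

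where T₀ and T_{l+1} are empty. Split each D by Lemma 2.4(a) into connected solid families, called *cores*.

The children of T are all cores and all essential single edges. The children of a core are its members, which are processed next. A part with only one child is identified with that child.

*Local graphs.* For cores we use Lemma 2.4(b). For T we build a tree decomposition by induction over the essential tiles T′, from the bottom up, keeping ∂T′ in one bag. Take the path of bags ∂T′ ∪ ∂T_i ∪ ∂T_{i+1} and attach the decompositions for the T_i. For each D, attach one bag containing the representatives of its boundedly many cores. The width is bounded.

*Routing.* The outer tiles and the essential edges partition T. In the incidence graph of this partition, give the outer tiles capacity 1 and everything else capacity 2. No single outer tile separates u from v. By the Max-Flow Min-Cut Theorem there is an integral flow of value 2. It yields two u–v paths with no outer tile in common.

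Distribute the requests {u,v} evenly over these two paths. Send the other requests along arbitrary paths of the incidence graph, and those of a core along paths inside that core. Whenever a path crosses an outer tile, it creates one request there.

At least m/K² of the requests were {u,v}. Counting also the requests of its core and its own, an outer tile therefore receives at most

m − ⌊m/2K²⌋ + 6K ≤ M

requests. Thus the recursion can continue, and every edge is used boundedly often. ∎

**Theorem 2.7.** *Let φ be an MSO-sentence and k ≥ 1. If φ is certifiable on the (q,k)-unbreakable graphs for every q, then it is certifiable on all connected graphs.*

*Proof.* First, the type is certifiable on the local graphs of Proposition 2.6. For bounded tree width this is Theorem 1.5. If F is (q,k)-unbreakable, its type is determined by the truth of φ in the connected graphs F⊕C for finitely many C. Each of these is (q+|C|,k)-unbreakable and an overlay of F of bounded load.

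The *frame* of an inner member of the decomposition has a *slot* for every child and a *pin* for every vertex in the boundary of a child. A slot is joined to the pins of its boundary, in order. The frame of a leaf consists of two adjacent pins. A pin is hosted at the corresponding vertex, a slot with its first pin, and edges are routed by (ii).

The disjoint union of the frames has bounded load, because a vertex v lies in the boundary of O(deg v) members. Indeed, for each such member with two or more boundary vertices, one of the paths in (ii) ends at v. The members with boundary {v} are determined by their sets of edges at v, and these sets form a laminar family.

In each frame we broadcast its name, its depth, the hosts of its roots, and its claimed type. Each slot also carries a type. The hosts check the following.

- Exactly one frame has depth 0. It has no roots, while all others do.
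- The slots hosted at v correspond bijectively to the frames whose first root is hosted at v. Corresponding objects have the same type and the same list of hosts, and the depth increases by one.
- Every vertex hosts at most one pin of each frame, and exactly one pin that is not a root.
- Pins are adjacent or coloured only in leaf frames. These correspond bijectively to the edges of G, with the correct hosts and colours.

If these checks succeed, substituting the frames for their slots identifies every pin with the unique non-root pin of its host. So the result is G. Finally, we certify that each local graph, an overlay of its frame, has the claimed type. By induction from the leaves all claimed types are correct. The type at depth 0 determines the truth of φ. ∎

## 3. Local predicates

We shall define disjoint paths in terms of bounded neighbourhoods. On a surface such a neighbourhood must contain entire faces, so we use a modified distance.

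**Definition 3.1.** Some edge colours are declared *long*. Two distinct vertices have *distance* 1 if they are adjacent or joined by a path whose edges share a long colour. This induces a metric.

(a) A *local predicate* is a GSO-formula ψ(x̄) evaluated in the subgraph induced by the vertices within a fixed distance of x̄.

(b) A class is *well covered* if, for every ρ, there is a w with the following property. Every graph in the class has a family of connected induced subgraphs of tree width at most w, such that each vertex lies in at most w of them and each ball of radius ρ lies in one of them.

**Lemma 3.2.** *Every first-order sentence over local predicates is certifiable on every well covered class.*

*Proof.* By the composition theorem for disjoint unions, a local predicate is a Boolean combination of local predicates that hold only for tuples of bounded diameter. We may assume that only such predicates occur. Elements at bounded Gaifman distance are then at bounded distance in our sense.

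By a theorem of Schwentick and Barthelmann [28], every first-order sentence is equivalent to one of the form ∃x̄∀y χ, where all quantifiers of χ are restricted to a Gaifman ball of fixed radius around y. We mark each x_i by a new colour, certified to occur once. We broadcast the truth values of the atoms among x̄, to be checked locally. What remains is a condition ∀y χ′(y) with a local predicate χ′.

As overlay we take disjoint copies of the members of a cover for a sufficiently large radius. The hosts check that each component is a copy of a subgraph, and they mark the vertex copies that lack a neighbour. Every vertex designates one of its copies. By Theorem 1.5 we certify that each designated copy satisfies χ′ and has no marked copy within the radius of χ′. Its ball is then the true one.

The negation of the sentence is treated in the same way. ∎

## 4. Graphs drawn on a surface

Let X be (q,k)-unbreakable with more than 3q vertices. Declaring the sides with at most q vertices to be small defines a tangle of order k+1. For |A| ≤ k, the graph X−A has a *main component*, which misses at most q vertices of X.

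A model of a K_t-minor is *central* for a tangle if there is no separation (A,B) of order less than t, with small side A, such that A∖B contains a branch set. In this section we treat graphs without a central K_t-minor.

**Definition 4.1.** (a) A *drawing* of X in a closed surface Σ places some vertices, the *nodes*, on Σ. It also specifies finitely many closed discs, called *cells* and *vortices*, which meet only in nodes and have no node in their interior. The graph X is the union of its nodes and of edge-disjoint subgraphs X_f, one for each disc f. The nodes in X_f are exactly those on f, and every other vertex lies in just one X_f. A cell has at most three nodes.

(b) A *decomposition* of a vortex f, with nodes w₁,…,w_m in cyclic order, is a path decomposition B₁,…,B_m of X_f with w_i ∈ B_i. Its *adhesion* is the maximum of |B_i∩B_{i+1}|. A drawing is *(a,q)-narrow* if it has at most a vortices, each with a decomposition of adhesion at most a, and all cells and bags have at most q vertices.

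(c) A drawing is *neat* if the nodes and the boundaries of the discs form a cellularly embedded multigraph O and, for every cell f, the graph X_f is connected, has an edge, and joins any two of its nodes by a path avoiding the third. The faces of O other than cells and vortices are called *regions*.

A drawing of a connected graph with a node and an edge can be made neat without changing the nodes. If two nodes of a cell are not joined as required, split it into two cells with fewer nodes. Discard cells without edges and discs without nodes. Finally, replace the regions by discs, which does not increase the Euler genus.

We use two results of Robertson and Seymour. The first is [22, (3.1)]; see [8] for the terminology in which we state it.

**Theorem 4.2.** *For every t there are θ and α with the following property. If a tangle of order at least θ in X has no central K_t-minor, then there is a set A of at most α vertices such that X−A has a drawing in a surface of Euler genus at most α. The drawing has at most α vortices, each with a decomposition of adhesion at most α. No set V(X_f)∪A contains the large side of a separation of the tangle whose separator includes A.*

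**Theorem 4.3** ([24]). *For every r there is a ν with the following property. Suppose that a subgraph of a graph is embedded in a closed disc and meets the rest only in vertices on the boundary. If an edge is surrounded by ν disjoint nested cycles in the disc, then deleting it preserves the existence of a linkage for any r or fewer pairs of terminals outside the disc.*

Given a neat drawing, let Γ be the barycentric subdivision of O. Its vertices are the nodes, the midpoints of edges, and the centres of faces. Every triangle has one corner of each sort, and hence three kinds of sides. Distances on Σ are measured in Γ.

**Definition 4.4.** (a) A neat drawing is *(ℓ,d)-flat* if Γ has diameter greater than 2d and, for every vertex z and all 1 ≤ ρ ≤ ℓ, there is a closed disc Δ(z,ρ) with the following properties. It is a union of triangles of diameter at most d. It contains all vertices within distance ρ of z, and its boundary vertices have distance exactly ρ from z.

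(b) The *encoding* X̂ of a neat drawing has as vertices the vertices of X, the edges of X, and the triangles of Γ, distinguished by colours.

- Edges of X are joined to their ends, and nodes to the triangles around them.
- Triangles with a common side are joined by an edge coloured by the kind of that side. For each pair of kinds, the edges of these two kinds get a long colour. Its components correspond to the vertices of Γ of one sort.
- A triangle is coloured according to whether it lies in a region, a cell, or the i-th vortex. If Σ is orientable, it is also coloured by its sign in a fixed orientation.
- For a cell f, the edges and non-nodes of X_f are joined to a triangle in f. For the i-th vortex they are coloured i, and the incidences of X_f get a long colour of their own.

Every vertex of X̂ has a *position* in Γ. A node is its own position, a triangle is positioned at its node, and the other elements of X_f at the centre of f. If X is connected, bounded distance in X̂ is equivalent to bounded distance of the positions.

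**Lemma 4.5.** *For all r and a there is an ℓ = ℓ(r,a) with the following property. For all d and Σ, each atom dp with at most r pairs is defined in X̂ by a first-order formula over local predicates. The same formula works for all neat (ℓ,d)-flat drawings of connected graphs in Σ with at most a vortices.*

*Proof.* Take ν from Theorem 4.3 and set

σ := 3ν+7 and ℓ := 3^{2r+a}(2σ+1).

Fix the terminals. Let T consist of their positions and the centres of the vortices. Note that two discs of diameter at most d cannot cover Σ. If their boundaries are disjoint, they are therefore nested or disjoint.

(1) *Nested cycles.* Suppose that Δ(z,σ) avoids T. For 1 ≤ i ≤ ν+1, let F_i be the union of the closed faces of O whose centres are within distance 3i of z. These sets are connected and lie within distance σ−3 of z. Each lies in the interior of the next. So the frontier of F_{i+1} contains a cycle of O surrounding F_i.

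We obtain ν disjoint nested cycles of O around all triangles at z. The disc bounded by the outermost one has distance at least 3 from T.

(2) *Discs around T.* Call a set of disjoint discs *admissible* if:

- each is a union of triangles, has diameter at most d, and meets T;
- their interiors contain all vertices within distance 2 of T;
- every vertex z not in their interiors has a disc Δ(z,σ) avoiding T.

We show that such a set exists. Fix a choice of the discs Δ(z,ρ). For x ∈ T, choose z_x such that Δ(z_x,σ) is maximal among the discs Δ(z,σ) containing x. If x ∈ Δ(z,σ), then either this disc lies in Δ(z_x,σ) or the two boundaries meet. In both cases z is interior to every disc Δ(z′,ρ) with

dist(z′,z_x) + 2σ < ρ.

Start with the centres z_x and ρ = 2σ+1. As long as two centres are within distance 2ρ, drop one and triple ρ. Every z_x continues to satisfy the above inequality for some remaining centre z′. At the end ρ ≤ ℓ, and the discs Δ(z′,ρ) have disjoint boundaries. The maximal ones form an admissible set.

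(3) *Replacing the outside by a surface.* Subdivide the edges of O at their midpoints. For each vortex f, and each cell f such that X_f contains a terminal, replace the edges on f by X_f. Call the result X_T. The replaced discs lie within distance 2 of T.

The graphs X and X_T have the same linkages in the following sense: one has a linkage for our terminals if and only if the other does. A path through a remaining cell can follow the boundary of the cell instead. Conversely, two consecutive boundary edges of such a cell can be shortened to one, and one edge can be replaced by a path, by neatness.

Let Δ₁,…,Δ_l be any admissible set, with boundary cycles C_i. Around Δ_i we draw a thin *collar*. It consists of ν concentric copies of C_i and a radial path from each vertex of C_i through its copies. Choose 2ν of these paths, or all of them if there are fewer, and call their outer ends *sockets*. List the sockets in cyclic order, following the orientation if Σ is orientable.

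Let Z be the union of the collars and of the portions of X_T in the discs Δ_i. Let Σ° be the surface outside the collars. A *mixed linkage* joins the terminals by disjoint curves composed of paths of Z and of arcs in Σ° between sockets. We claim that X_T has a linkage if and only if there is a mixed one.

Suppose that there is a mixed linkage. Add its arcs and the collars to X_T, in general position, with new vertices at all crossings. Subdivide so that each new edge lies in one triangle outside the discs. The resulting graph has a linkage. By admissibility and (1), every new edge is surrounded by ν old cycles in a plane portion without terminals. By Theorem 4.3 we can delete the new edges one by one. Hence X_T has a linkage.

Conversely, a linkage of X_T consists outside the discs of arcs with ends on the cycles C_i. Two arcs with a common end can be merged and pushed off that vertex. After an isotopy, the arcs cross an annulus around each Δ_i along the radial lines. Put 2ν concentric cycles and all radial paths into this annulus, so that the inner ν cycles belong to the collar.

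Consider an edge of an unchosen radial path between the two middle cycles. It is surrounded by ν nested cycles made of concentric cycles and chosen radial paths. By Theorem 4.3 all such edges can be deleted. A linkage in the remaining graph is a mixed linkage. This proves the claim.

(4) *Definability.* The existence of a mixed linkage depends on two finite pieces of information:

- which pairings of sockets and terminals can be linked in Z;
- which pairings of sockets can be joined by disjoint arcs in Σ°.

By the classification of surfaces, the second depends only on Σ and the numbers of sockets. If Σ is not orientable, the directions of the cyclic orders are irrelevant.

The first is GSO-definable in a bounded neighbourhood of T, since Z is interpretable in boundedly many copies of it. Admissibility is also definable there, since the last condition is automatic for vertices farther than d from T. To recognise discs, note that a connected surface with nonempty boundary, made of triangles, is a disc exactly if each of its cycles is the boundary of a set of its triangles.

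The required formula quantifies one triangle in each vortex. It then asserts, by a local predicate, that there are admissible discs and sockets for which a mixed linkage exists. ∎

**Lemma 4.6.** *For fixed a and q, the encodings of neat (a,q)-narrow drawings of connected graphs in surfaces of bounded genus form a well covered class. If Γ has bounded diameter, then X has bounded tree width.*

*Proof.* Fix a vertex of Γ. The *level* of a vertex of X̂ is the distance of its position from this vertex. It suffices to show that boundedly many consecutive levels induce a graph of bounded tree width. The components of these graphs then form the cover.

Consider the triangles first. They induce a subgraph of the dual of Γ. If its tree width is large, it contains a large wall, and hence a large subwall embedded in a disc (see [8, Section 4]). We thus find many disjoint nested cycles with the fixed vertex outside. A shortest path of Γ to a triangle of the innermost cycle crosses the others in distinct edges. This is impossible if all these cycles lie in few consecutive levels.

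Now assign to every vertex of X̂ a connected set of triangles near its position.

- A triangle gets itself, and a node gets the triangles around it.
- The other elements of a cell get the triangles of the cell.
- A vertex of a vortex f gets, in addition, the triangles of f at all w_i whose bag B_i contains it. An edge of f gets those at one w_i whose bag contains both its ends.

Adjacent vertices get intersecting or adjacent sets, and each triangle is used boundedly often. Replacing every triangle in a tree decomposition by the vertices using it gives the required bound. ∎

**Lemma 4.7.** *For all r and t there are numbers k₀ and g such that, for all k ≥ k₀ and q, the following holds. Let X be a (q,k)-unbreakable graph of sufficiently large tree width without a central K_t-minor. Then there are a ≤ k₀ and a set A with |A| ≤ a such that the main component X′ of X−A has a neat, (a,q)-narrow, (ℓ(r+a,a),d)-flat drawing in a surface of Euler genus at most g. Here d is bounded, and the encoding is an overlay of X′ of bounded load.*

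*Proof.* Take θ and α from Theorem 4.2, and put g := α and a_g := α. For j = g,…,0 define

ℓ_j := ℓ(r+a_j, a_j) and a_{j−1} := a_j + (2a_j+3)(2ℓ_j+1).

Let k₀ := max(t, θ, 3a_{−1}+3). None of these numbers depends on q.

(1) *Choice of the drawing.* In all drawings below, a cell or bag together with A is one side of a separation of X of order at most k. So it has at most q vertices or misses at most q vertices of X. Since X has large tree width, we obtain:

(†) *A bag that induces a subgraph of bounded tree width has at most q vertices.*

By its last assertion, Theorem 4.2 provides an (α,q)-narrow drawing of X−A. When we pass to a main component we delete at most q vertices, and we merge the bag of each deleted node into a neighbouring bag. The adhesion does not grow, and (†) restores the bound q. A vortex that loses all its nodes is disjoint from the main component.

Let j be minimal such that, for some A with |A| ≤ a_j, the main component X′ of X−A has an (a_j,q)-narrow drawing in a surface of Euler genus at most j. For this A, choose a neat such drawing with as few nodes as possible. Write a := a_j and ℓ := ℓ_j.

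(2) *Every cycle C of Γ of length at most 2ℓ+1 bounds a closed disc with at most q nodes.*

Delete the nodes on C, the ends of the edges whose midpoints lie on C, and the nodes of the cells whose centres lie on C. If C passes through the centre of a vortex, it enters and leaves at points of the form w_i or the midpoint of w_iw_{i+1}. Delete the two corresponding sets B_i∩B_{i+1}, taken to be empty for i = m. This splits the vortex into two.

We have deleted at most (2a+3)(2ℓ+1) vertices. The new main component has an (a_{j−1},q)-narrow drawing in one component of Σ∖C. By minimality of j, capping this component does not reduce the Euler genus. So C separates Σ and its other side is a disc. The nodes in that disc lie outside the new main component, which proves the claim.

Every vertex of such a disc is a node or adjacent to a node in the disc. Hence the disc has diameter at most 3q.

(3) *Flatness.* Let d := 2(ℓ+3q). By Lemma 4.6, Γ has diameter greater than 2d. Given z and ρ ≤ ℓ, let N be the union of the triangles with a corner at distance less than ρ from z. Take a breadth-first tree of its 1-skeleton. Let U be the union of this tree and the discs that (2) provides for its fundamental cycles. Then U has diameter at most d.

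After contracting the tree, any two of these discs are nested or meet in one point, since they do not cover Σ. So U is contractible, and its complement is a single face of the 1-skeleton of N. This face is not a triangle of N, because Γ has diameter greater than d.

Thus U consists of N and some further faces of its 1-skeleton. Any two triangles of U are therefore joined by a chain of triangles with common sides. Being contractible, U is a closed disc. Its boundary vertices lie on the frontier of N, so we can take Δ(z,ρ) := U.

(4) *Load.* Host each triangle at its node and each edge of X′ at one of its ends. Cells are connected and of bounded size, so everything belonging to a cell can be routed inside it. It remains to route the edges of O on the vortices.

If the region on the other side of such an edge has no further vortex edge, we follow the rest of its boundary. This uses every boundary edge of a cell at most once. We show that only boundedly many vortex edges remain. They can be routed arbitrarily.

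Suppose that a region has two edges of the same vortex f. Their midpoints and the two centres form a 4-cycle. Let D be its disc from (2). The nodes of f in D form a cyclic interval of length at most q.

If this is an ordinary interval w_i,…,w_{i′}, absorb all nodes and discs in D into f. Merge them with B_i,…,B_{i′} and one adjacent bag. Deleting boundedly many vertices from the new bag leaves only subgraphs of cells, so (†) applies. We obtain a narrow drawing with fewer nodes, a contradiction. Hence the interval contains w_m and w₁, and both edges are among the first or last q+1 edges of f.

Finally, suppose that two regions each have an edge of f and an edge of another vortex f′. The four centres and four midpoints form an 8-cycle. By (2), the two edges of f are at most q steps apart. So each pair f, f′ accounts for boundedly many edges. ∎

**Proposition 4.8.** *For all r and t there is a k₀ such that, for all k ≥ k₀ and q, every sentence of width r is certifiable on the (q,k)-unbreakable graphs without a central K_t-minor.*

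*Proof.* Theorem 1.5 covers graphs of bounded tree width. For the others, Lemmas 1.7 and 4.7 reduce the task to a sentence of width r+a on X′. We use the encoding as an overlay.

The hosts check that it contains the incidence graph of X′, that the three kinds of sides form perfect matchings on the triangles, and that the triangles induce a connected graph. Gluing the triangles then yields a closed surface.

As in [9], we determine the surface by counting. Its Euler characteristic is the number of vertices of Γ minus half the number of triangles. It is orientable exactly if the graph of triangles is bipartite. This is decided by the 2-colouring of a spanning tree, which also provides the signs.

The remaining conditions for a neat flat drawing with at most a vortices are first-order statements over local predicates. Once they hold, our sentence is equivalent to such a statement, by Lemma 4.5. All of them are certifiable by Lemmas 3.2 and 4.6. ∎

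## 5. Clique minors and spanning trees

For graphs with a central clique minor we need two more results.

**Theorem 5.1** (Robertson, Seymour [21, Section 5]). *Let Z be a set of vertices of a graph that has a clique minor with at least 3|Z|/2 branch sets. Suppose that there is no separation (A,B) of order less than |Z| with Z ⊆ A and a branch set in B∖A. Then, for every partition Z₁,…,Z_m of Z, there are disjoint connected subgraphs H_i with V(H_i)∩Z = Z_i.*

**Theorem 5.2** (Lau [18]). *If no set of fewer than 26s edges of a multigraph separates two vertices of a set S, then there are s edge-disjoint trees each containing S.*

The verifier cannot take unbreakability for granted. When the degree is bounded, trees provide a witness.

**Lemma 5.3.** *Let X be a connected (q,26(s+1))-unbreakable graph of degree at most δ, with at least D := (s+1)(q+1) vertices, where q ≥ 1. Then X has a family of boundedly many connected subgraphs, each with an edge, such that:*

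- *every vertex is within distance D of each of them;*
- *every set of at most s edges avoids one of them.*

*Proof.* Colour the edges with boundedly many colours, so that no colour repeats in a connected subgraph with D vertices. For a set P of at most s colours, choose a maximal family of disjoint trees that have q+1 vertices and use no colour from P.

Every vertex lies in a subtree of X with D vertices. Deleting the edges with colours in P leaves a component with at least q+1 vertices, which must meet a chosen tree. So every vertex is within distance D of a chosen tree.

Contract the chosen trees. By unbreakability, no set of at most 26(s+1) edges separates two of them. Apply Theorem 5.2 and undo the contraction. We obtain s+1 connected subgraphs that contain all chosen trees and share no other edges. Any s edges with colours in P avoid one of these subgraphs. Take the subgraphs for all P. ∎

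**Proposition 5.4.** *Let r ≥ 1, t := 5r, s := 2rδ, and k ≥ max(t, 26(s+1)). For every q, every sentence of width r is certifiable on the (q,k)-unbreakable graphs of degree at most δ with a central K_t-minor.*

*Proof.* We may assume that X is large. We check the degrees and certify the subgraphs of Lemma 5.3. For their second property we broadcast a list of subsets of the family. Each edge checks that the set of subgraphs containing it is on the list. Everyone checks that no s entries cover the family.

Let (A,B) be a separation of order at most 2r. One of the subgraphs avoids all edges at A∩B, so it lies in A∖B or in B∖A. The opposite side is within distance D of A∩B. Hence one side has at most q′ vertices, for a bounded q′.

Next we colour and certify the branch sets of a K_t-minor. We also certify that B∖A contains no branch set whenever (A,B) has order at most 2r and |B| ≤ q′. This holds for a central minor in a large graph, and it is a first-order condition. Lemma 3.2 applies, since graphs of bounded degree are well covered by their balls. Successful checks therefore guarantee:

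(∗) *If (A,B) has order at most 2r and B∖A contains a branch set, then |A| ≤ q′.*

For a separation (A,B), let X_A be the graph X[A] with A∩B turned into a clique. We claim that X has a linkage if and only if X_A has one for every separation of order at most 2r such that A contains the terminals and |A| ≤ q′. Necessity is clear.

For sufficiency, choose (A,B) of minimal order with the terminals in A and a branch set in B∖A. Its order is at most 2r, since A could be the set of terminals. By (∗), X_A has a linkage. At least 3r branch sets lie in B∖A. By minimality, Theorem 5.1 applies to Z := A∩B in X[B]. The edges of the linkage inside Z partition Z into paths and single vertices. Replacing these by the subgraphs H_i gives a linkage in X.

Thus dp is first-order definable, and we conclude by Lemma 3.2. ∎

The following lemma is a case of the argument of Grohe and Marx [15].

**Lemma 5.5.** *Let k ≥ t := 3h², and let X be a (q,k)-unbreakable graph with a central K_t-minor. If X has h vertices of degree greater than q, then it contains a subdivision of K_h.*

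*Proof.* Let W be a set of h such vertices. Replace each v ∈ W by h−1 copies adjacent to the neighbours of v outside W. Let Z be the set of all copies. At least t−h ≥ 3|Z|/2 branch sets avoid W.

Suppose that a separation (A,B) violates the hypothesis of Theorem 5.1 for these branch sets. Then some copy lies outside B. Removing Z and adding W to both sides gives a separation of X of order less than h². Its first side contains the neighbourhood of a vertex of W, so the second side is small. This contradicts centrality.

Hence Theorem 5.1 joins the copies in pairs, as required for K_h. ∎

## 6. Topological minors and immersions

Proposition 5.4 needs k to be large in terms of the degree, whereas Lemma 5.5 bounds the degree only in terms of q. For this reason we apply Theorem 2.7 twice.

**Proposition 6.1.** *For every δ, every FO+DP-sentence is certifiable on the graphs of degree at most δ.*

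*Proof.* Let ψ be the conjunction of the sentence with the statement that all degrees are at most δ. Let r ≥ 1 be its width and t := 5r. Choose k large enough for Propositions 4.8 and 5.4.

Consider a (q,k)-unbreakable graph. If it has a vertex of degree greater than δ, we refute ψ by exhibiting this vertex. If it has at most 3q vertices, we use Theorem 1.5. Otherwise one of the two propositions applies. By Theorem 2.7, ψ is certifiable on all connected graphs. The degree bound itself is checked locally. ∎

**Theorem 6.2.** *For every FO+DP-sentence φ and every h, the class of graphs that satisfy φ and contain no subdivision of K_h has a compact proof labelling scheme.*

*Proof.* The class is defined by an FO+DP-sentence ψ. Let t := 3h², and choose k ≥ t large enough for Proposition 4.8. Fix q, and consider a (q,k)-unbreakable graph X with more than 3q vertices.

- If X contains a subdivision of K_h, we refute ψ by exhibiting one.
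- If X has no central K_t-minor, we use Proposition 4.8.
- Otherwise, by Lemma 5.5, fewer than h vertices have degree greater than q. Deleting them leaves a main component of degree at most q. We use Lemma 1.7 and Proposition 6.1.

By Theorem 2.7, ψ is certifiable on all connected graphs. Lemma 1.6 gives the scheme. ∎

**Corollary 6.3.** *The following classes have compact schemes:*

(a) *every class defined by finitely many excluded topological minors, and in particular every minor-closed class;*

(b) *every class closed under weak immersions.*

*Proof.* We may assume that the class omits some graph.

(a) This is immediate from Theorem 6.2. A minor-closed class has finitely many excluded minors [23]. Excluding one minor amounts to excluding finitely many topological minors.

(b) By [25], the class is defined by finitely many excluded immersions. Let m ≥ 1 bound their numbers of vertices and edges. Form G* by replacing each vertex of G by a clique of size m, and each edge by a coloured vertex adjacent to both cliques. This is an overlay of bounded load.

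An excluded graph H is immersed in G if and only if its vertices can be mapped to distinct cliques, and its edges to disjoint paths of G* between the corresponding cliques. This is expressible in FO+DP.

If G* contains a subdivision of K_h with h := m²+2m+2, then its branch vertices lie in at least m different cliques. So G has an immersion of K_m and is not in the class. By the proof of Theorem 6.2, applied to G*, membership is therefore certifiable. Members of the class contain no subdivision of K_m, so Lemma 1.6 applies. ∎

The size O(log n) is optimal, since the corollary includes forests [14]. Finally, we show that the excluded topological minor cannot be dispensed with.

**Proposition 6.4.** *There is an FO+DP-sentence φ with the following property. If a subgraph-closed class contains a subdivision of K_{2t} with n vertices, then every scheme for φ that is correct on the coloured members of the class needs Ω(t) bits on n-vertex graphs.*

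*Proof.* Call the subdivided edges *threads*. Colour the branch vertices u₁,…,u_t red and v₁,…,v_t blue. Let J and J′ be connected graphs on {1,…,t}. Keep all threads u_iv_i, the threads u_iu_j for ij ∈ J, and the threads v_iv_j for ij ∈ J′. Delete one fixed edge from every other thread, and call the result G(J,J′).

Two coloured vertices x, y are joined by an intact thread exactly if they are adjacent or their deletion leaves an uncoloured component adjacent to both. Such components can be described by dp(z,z′,x,x,y,y). So one sentence φ expresses that J = J′.

Fix one edge on each thread u_iv_i. These t edges separate a half depending only on J from a half depending only on J′. If accepted certificates for G(J,J) and G(J′,J′) agree on the 2t ends of these edges, then G(J,J′) is accepted too. There are 2^{Ω(t²)} choices of J, so some certificate has Ω(t) bits. ∎

For example, subdivide every edge of K_t exactly t times, for all t, and take all subgraphs. This class has bounded expansion, and φ needs Ω(n^{1/3}) bits on it.

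## 7. Conclusion

Flows of bounded size allow the separators of a suitable decomposition to be represented by single vertices. We used this to reduce the certification of MSO-properties to unbreakable graphs. There, disjoint paths became locally definable, by means of either a surface or a clique minor. Together these steps give compact schemes for disjoint-paths logic whenever a topological minor is excluded.

Theorem 2.7 holds for arbitrary graphs, but it places the certificates on the edges. Sparsity was needed to move them to the vertices.

**Problem 7.1.** Does Theorem 2.7 remain true when certificates are placed on the vertices?

Our constants depend on representatives of MSO-types and on Theorem 4.3, and we have not tried to estimate them.

**Problem 7.2.** Can the absence of a subdivision of K_h be certified with h^{O(1)} log n bits?

## References

1. L. Blin, F. Fomin, P. Fraigniaud, S. Gay, P. Golovach, P. Montealegre, I. Rapaport, and I. Todinca, *What can be computed locally revisited: first-order logic on sparse graphs in distributed computing*, preprint.
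2. A. Blumensath, *Guarded second-order logic, spanning trees, and network flows*, Log. Methods Comput. Sci. 6 (1:4), 2010.
3. M. Bojańczyk and M. Pilipczuk, *Definability equals recognizability for graphs of bounded treewidth*, LICS 2016.
4. N. Bousquet, L. Feuilloley, and T. Pierron, *Local certification of graph decompositions and applications to minor-free classes*, arXiv:2108.00059.
5. Y.-J. Chang, Y.-X. Lee, and M.-T. Tsai, *Local certification of vertex and edge connectivity*, arXiv:2607.13677.
6. L. Cook, E. J. Kim, and T. Masařík, *A tight meta-theorem for LOCAL certification of MSO₂ properties within bounded treewidth graphs*, PODC 2025; arXiv:2503.19671.
7. R. Diestel, *Graph Theory*, Springer.
8. R. Diestel, K. Kawarabayashi, T. Müller, and P. Wollan, *On the excluded minor structure theorem for graphs of large treewidth*, J. Combin. Theory Ser. B 102, 2012.
9. L. Esperet and B. Lévêque, *Local certification of graphs on surfaces*, Theoret. Comput. Sci. 909, 2022.
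10. L. Feuilloley, P. Fraigniaud, P. Montealegre, I. Rapaport, É. Rémila, and I. Todinca, *Compact distributed certification of planar graphs*, PODC 2020.
11. L. Feuilloley, P. Fraigniaud, P. Montealegre, I. Rapaport, É. Rémila, and I. Todinca, *Local certification of graphs with bounded genus*, Discrete Appl. Math. 325, 2023.
12. P. Golovach, G. Stamoulis, and D. Thilikos, *Combing a linkage in an annulus*, SIAM J. Discrete Math. 37, 2023.
13. P. Golovach, G. Stamoulis, and D. Thilikos, *Model-checking for first-order logic with disjoint paths predicates in proper minor-closed graph classes*, SODA 2023.
14. M. Göös and J. Suomela, *Locally checkable proofs in distributed computing*, Theory Comput. 12, 2016.
15. M. Grohe and D. Marx, *Structure theorem and isomorphism test for graphs with excluded topological subgraphs*, SIAM J. Comput. 44, 2015.
16. T. Korhonen, *Linear-time algorithms for k-edge-connected components, k-lean tree decompositions, and more*, STOC 2025.
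17. A. Korman, S. Kutten, and D. Peleg, *Proof labeling schemes*, Distrib. Comput. 22, 2010.
18. L. C. Lau, *An approximate max-Steiner-tree-packing min-Steiner-cut theorem*, Combinatorica 27, 2007.
19. D. Lokshtanov, M. S. Ramanujan, S. Saurabh, and M. Zehavi, *Reducing CMSO model checking to highly connected graphs*, ICALP 2018.
20. N. Robertson and P. Seymour, *Graph minors VII: Disjoint paths on a surface*, J. Combin. Theory Ser. B 45, 1988.
21. N. Robertson and P. Seymour, *Graph minors XIII: The disjoint paths problem*, ibid. 63, 1995.
22. N. Robertson and P. Seymour, *Graph minors XVI: Excluding a non-planar graph*, ibid. 89, 2003.
23. N. Robertson and P. Seymour, *Graph minors XX: Wagner's conjecture*, ibid. 92, 2004.
24. N. Robertson and P. Seymour, *Graph minors XXII: Irrelevant vertices in linkage problems*, ibid. 102, 2012.
25. N. Robertson and P. Seymour, *Graph minors XXIII: Nash-Williams' immersion conjecture*, ibid. 100, 2010.
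26. N. Schirrmacher, S. Siebertz, G. Stamoulis, D. Thilikos, and A. Vigny, *Model checking disjoint-paths logic on topological-minor-free graph classes*, LICS 2024.
27. N. Schirrmacher, S. Siebertz, and A. Vigny, *First-order logic with connectivity operators*, ACM Trans. Comput. Log. 24, 2023.
28. T. Schwentick and K. Barthelmann, *Local normal forms for first-order logic with applications to games and automata*, Discrete Math. Theor. Comput. Sci. 3, 1999.
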